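\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{exmp}[thm]{Example}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\hs}{\mathfrak h}
\newcommand{\Restate}[4]{\medskip\par\noindent{\bf #1 \ref{#2} #3} {\it #4}\par\medskip}

\begin{document}
\title[Cocompactly cubulating polynomial mapping tori]{Cocompactly cubulating mapping tori of polynomial growth free group automorphisms}
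\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a free group of finite rank and let $G=F\rtimes_\Phi\Z$, where $\Phi\in\Out(F)$ grows polynomially. We show that $G$ virtually acts properly and cocompactly on a CAT(0) cube complex if and only if it is \emph{chargeless}, a linear condition on the homology of centralisers, and that $G$ is then virtually compact special. The condition holds whenever $\Phi$ has the largest growth rate allowed by the rank. This answers a question of Hagen and Wise.

The proof rests on two combination theorems that assume no hyperbolicity. First, every acylindrical graph of virtually compact special groups with infinite cyclic edge groups is virtually compact special. Second, a graph of virtually special cubulated groups, whose edge groups are virtually abelian and virtually generated by elements that are convex on both sides, is virtually compact special if and only if it is balanced.
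\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
This paper concerns proper, cocompact actions of free-by-cyclic groups $G=F\rtimes_\Phi\Z$ on CAT(0) cube complexes, where $F$ is free of finite rank. Throughout, a \emph{cubulation} is an action that is both proper and cocompact. Hagen and Wise cubulated $G$ for atoroidal $\Phi$ \cite{HW15}; see also \cite{DKM}. At the other extreme are the polynomially growing automorphisms, whose mapping tori occur as the peripheral subgroups of all other free-by-cyclic groups \cite{DL}.

In the polynomial case there are several known obstructions. Gersten's group is not CAT(0) \cite{Ger}. Munro and Petyt found a coarse obstruction to cubulation \cite{MP}, and Bongiovanni, Ghosh, G\"ultepe and Hagen showed that $G$ is quasi-isometric to a finite-dimensional CAT(0) cube complex exactly when it is \emph{unbranched} \cite{BGGH}. Being unbranched does not suffice for a cubulation, as is shown by graph manifolds \cite{HP,BGGH} and by Delage's examples \cite{Del}.

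In the positive direction, $G$ is cubulated when $F$ has rank two \cite{BK}. Button obtained free actions on CAT(0) cube complexes when $G$ is tubular \cite{But}. Hagen and Wise obtained free actions for a class containing examples of every growth rate \cite{HW}, but their cube complexes are in general infinite-dimensional. They ask which polynomially growing $\Phi$ admit cocompact actions. In particular, they ask whether $G$ is virtually cubulated when $\Phi$ is \emph{fast}, meaning that its growth rate is $\rk(F)-1$ \cite[Question 1.3]{HW}. We answer both questions, up to finite index.

\subsection{The classification}
Call $z\in G-\{1\}$ \emph{singular} if its centraliser $C_G(z)$ contains a nonabelian free group.

\begin{defn}[Chargeless]\label{defn:chargeless}
The group $G$ is \emph{chargeless} if for each singular $z$ there is a homomorphism $\chi:C_G(z)\to\Q$ such that $\chi(z)\neq0$, while $\chi(z')=0$ for every singular $z'\in C_G(z)$ with $\langle z\rangle\cap\langle z'\rangle=\{1\}$.
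\end{defn}

The name comes from the corresponding condition on graph manifolds, where the singular elements are the powers of Seifert fibres \cite{HP}.

\Restate{Theorem}{thm:main}{(Simplified version).}{Let $\Phi\in\Out(F)$ grow polynomially and let $G=F\rtimes_\Phi\Z$. The following are equivalent:
\begin{itemize}
\item a finite-index subgroup of $G$ acts properly and cocompactly on a CAT(0) cube complex;
\item $G$ is virtually compact special;
\item $G$ is chargeless.
\end{itemize}}

The full statement adds a fourth condition. It reduces the problem to the linearly growing subgroups at the bottom of Macura's hierarchy, where it becomes a finite system of linear equations. Superlinear growth therefore creates no new obstruction.

\Restate{Corollary}{cor:fast}{(Fast mapping tori).}{If $\Phi$ is fast, then $G$ is virtually compact special.}

A random unipotent polynomially growing automorphism is fast, in the model of \cite[Sec.~7.1]{HW}. Its mapping torus is thus asymptotically almost surely virtually compact special, and in particular linear over $\Z$.

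\subsection{Splittings over abelian subgroups}
The combination theorems of Hsu--Wise \cite{HsW15}, Haglund--Wise \cite{HaW12} and Wise \cite{Wis21} require some form of hyperbolicity. So does Li's recent theorem on doubles \cite{Li}. Polynomial mapping tori have no nontrivial relatively hyperbolic structure, so we need results of a different kind.

An infinite-order element of a cubulated group is \emph{convex} if it acts cocompactly on a convex subcomplex. A group is \emph{balanced} if $gz^mg^{-1}=z^n$, with $z$ of infinite order, implies $|m|=|n|$.

\Restate{Theorem}{thm:abelian}{(Abelian edge groups).}{Let $G$ split as a finite graph of groups in which each vertex group has a virtually special cubulation. Suppose that each edge group has a finite-index abelian subgroup generated by elements that are convex on both sides. Then $G$ is virtually compact special if and only if it is balanced.}

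Neither acylindricity nor a cubulation of $G$ is assumed. Up to finite index, the theorem contains the constructions of cocompact cubulations for graphs of free groups with cyclic edge groups \cite{HsW10}, for tubular groups \cite{Wis14}, and for chargeless graph manifolds \cite{HP}. It also settles the linear case of Theorem~\ref{thm:main}.

The main step is to recubulate each vertex group so that finitely many chosen convex elements have prescribed translation lengths, and so that the hyperplanes cutting each of them are pairwise disjoint. Unwanted crossings are removed by making walls turn back along axes. Turning walls is an idea from \cite{HsW15}, and it is also central in \cite{HW}. Here the turns are realised as folds in the trees dual to a special cubulation, and the folded walls remain embedded and convex. The edge spaces then become standard tori, and specialness follows from omnipotence of free groups and Hrushovski's extension theorem.

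\subsection{Acylindrical cyclic splittings}
For cyclic edge groups, acylindricity makes every other hypothesis unnecessary.

\Restate{Theorem}{thm:cyclic}{(Cyclic edge groups).}{Let $G$ split as a finite, acylindrical graph of virtually compact special groups with infinite cyclic edge groups. Then $G$ is virtually compact special.}

This supplies the cocompact cubulation sought in \cite[Question 1.2]{HW} whenever the vertex groups are virtually compact special. Gersten's group, a double HNN extension of $\Z^2$ over cyclic subgroups, shows that acylindricity cannot be omitted.

Theorem~\ref{thm:cyclic} does not follow directly from Theorem~\ref{thm:abelian}, because the edge groups need not be convex. Consider the fast automorphism $a\mapsto a$, $b\mapsto ba$, $c\mapsto b^{-1}ca^2$. Its mapping torus is obtained from $\langle a,b,t\rangle$ by conjugating $bt$ to $a^2t$. In every cubulation, the convex directions of $\langle a,t\rangle\cong\Z^2$ are $t$ and $at$, so $a^2t$ is diagonal. We handle this by attaching a flat along the axis of $bt$, with that axis as its diagonal.

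Proposition~\ref{prop:necessary} shows that being chargeless is necessary for every $\Phi$. We do not prove sufficiency when $\Phi$ grows exponentially.

\begin{question}
Is every chargeless free-by-cyclic group virtually compact special? Which chargeless polynomial mapping tori are cubulated without passing to a finite-index subgroup?
\end{question}

\subsection{Outline}
Section~\ref{sec:background} collects facts about special cubulations and convex elements. The folding construction occupies Section~\ref{sec:folding}. Theorems~\ref{thm:abelian} and~\ref{thm:cyclic} are proved in Sections~\ref{sec:abelian} and~\ref{sec:cyclic}, and Section~\ref{sec:tori} applies them to mapping tori.

\section{Background}\label{sec:background}

\subsection{Cube complexes}
We use \cite{Wis21} as a reference for CAT(0) cube complexes, and \cite{Sag,HrW} for cube complexes dual to wallspaces. Distances are combinatorial. The carrier of a hyperplane $H$ is $N(H)$, and the complement of a halfspace $\hs$ is $\hs^*$. Two distinct hyperplanes \emph{contact} if their carriers meet, and \emph{osculate} if they contact without crossing. A hyperplane or wall \emph{cuts} $g$ if, for a vertex $x$, it separates $g^nx$ from $g^{-n}x$ for all large $n$. We write $\cH(g)$ for the set of hyperplanes cutting $g$.

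We freely use the following facts about a finite-dimensional CAT(0) cube complex $X$.
\begin{itemize}
\item Finitely many pairwise intersecting convex subcomplexes share a vertex (the Helly property).
\item The convex hull of a bounded neighbourhood of a convex subcomplex lies in a bounded neighbourhood of it.
\item For convex $Y,Z$, the gate projection of $Z$ to $Y$ is a convex subcomplex within distance $d(Y,Z)$ of $Z$. Its hyperplanes are those crossing both $Y$ and $Z$.
\item Among $n$ hyperplanes separating two convex subcomplexes, at least $n/\dim X$ form a nested chain.
\end{itemize}

Given a cubulation of $G$, a subgroup is \emph{convex} if it acts cocompactly on a convex subcomplex. This property depends only on the commensurability class of the subgroup, and it is preserved by finite intersections.

\subsection{Special cubulations}
We call a cubulation $G\curvearrowright X$ \emph{special} if:
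\begin{itemize}
\item the action is free, and no element exchanges the two sides of a hyperplane;
\item no two hyperplanes in the same orbit contact;
\item if $H$ and $H'$ osculate, then no translate of $H'$ crosses $H$.
\end{itemize}
Up to passing to finite-index subgroups, this agrees with the definition in \cite{HaW08}; see \cite[Prop.~3.10]{HaW08}. A cubulation is \emph{virtually special} if its restriction to a finite-index subgroup is special. A group is \emph{virtually compact special} if a finite-index subgroup has a special cubulation.

Suppose that $G\curvearrowright X$ is special. Then $G$ embeds in a right-angled Artin group, and $X$ embeds equivariantly as a convex subcomplex of the universal cover of its Salvetti complex \cite{HaW08}. In particular, roots in $G$ are unique, and virtually abelian subgroups of $G$ are abelian. Each orbit of hyperplanes is the edge set of a tree $T$, and there is an equivariant cubical map $\pi_T:X\to T$. An edge of $T$ cuts $g$ exactly when $g$ is hyperbolic on $T$ and the edge lies on its axis.

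\begin{thm}[Separability]\label{thm:sep}
Let $G\curvearrowright X$ be a cubulation.
\begin{enumerate}
\item If it is virtually special, then every product of at most three convex subgroups is separable in $G$ \cite[Cor.~7.9]{HaW08}, \cite[Thm.~A.1]{Rey}, \cite[Prop.~4.13]{She}.
\item If hyperplane stabilisers, and products of two of them, are separable, then it is virtually special \cite[Thm.~9.19]{HaW08}.
\end{enumerate}
\end{thm}

A \emph{colouring} is an equivariant map $c$ from the halfspaces of $X$ to a finite $G$--set with a fixed-point-free involution, such that $c(\hs^*)=c(\hs)^*$. The colour of a hyperplane is the pair of colours of its halfspaces. The next lemma is immediate: pass to the kernel of the action on the colours.

\begin{lem}\label{lem:colour}
A cubulation of a torsion-free group is virtually special if it has a colouring in which contacting hyperplanes have distinct colours, and no pair of colours occurs on both a crossing pair and an osculating pair.
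\end{lem}

\begin{lem}[Cores]\label{lem:core}
Let $G\curvearrowright X$ be special and let $A\leq G$ be finitely generated and abelian. Every $A$--invariant convex subcomplex $Z$ contains an $A$--invariant convex subcomplex whose hyperplanes are exactly those cutting some element of $A$.
\end{lem}

\begin{proof}
For each of the finitely many trees $T$, let $M_T$ be the fixed set of $A$ if this is nonempty, and otherwise the line along which $A$ translates. Every $A$--invariant subtree meets $M_T$. Intersecting $Z$ successively with the convex subcomplexes $\pi_T^{-1}(M_T)$, we find a vertex $x\in Z$ that projects into every $M_T$. Take the convex hull of $Ax$.
\end{proof}

\subsection{Convex elements and lines}
Fix a cubulation $G\curvearrowright X$. A \emph{line} is a commensurability class of convex infinite cyclic subgroups. We write $z\in\ell$ if $\langle z\rangle$ belongs to the line $\ell$, and put $\cH(\ell)=\cH(z)$.

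A virtually abelian subgroup is \emph{highest} if none of its finite-index subgroups lies in an abelian subgroup of larger rank. The cubical flat torus theorem \cite[Thm.~3.6]{WW} says that a highest subgroup of rank $p$ acts cocompactly on a convex subcomplex $C_1\times\cdots\times C_p$, where each $C_i$ is a quasiline.

\begin{lem}[Decomposition]\label{lem:decomp}
Every infinite-order $a\in G$ has a positive power of the form $z_1\cdots z_k$, where the $z_i$ commute and belong to distinct lines. If the commensurator of $\langle a\rangle$ is cyclic, then $a$ is convex.
\end{lem}

\begin{proof}
Abelian subgroups have rank at most $\dim X$. Hence a power of $a$ lies in a highest free abelian subgroup $A$, which we may assume preserves each $C_i$ and its ends. Translation along $C_i$ defines a homomorphism $\tau_i:A\to\Z$ whose kernel consists of the elements with bounded orbits in $C_i$. By properness, $(\tau_i)_i$ embeds $A$ with finite index in $\Z^p$. An element with only its $i$th coordinate nonzero has a power acting cocompactly on $C_i\times\{\text{vertex}\}$, so it is convex. This proves the first claim. The second follows, because each $z_i$ commensurates $\langle a\rangle$.
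\end{proof}

\begin{lem}[Translation homomorphism]\label{lem:chi}
Let $z$ be convex. There is a homomorphism $\chi_z:C_G(z)\to\Q$ with $\chi_z(z)=1$, such that each $g\in C_G(z)$ has a positive power $g^r$ acting on $\cH(z)$ as $z^{r\chi_z(g)}$. If $z'\in C_G(z)$ is convex and belongs to a different line, then $\chi_z(z')=0$.
\end{lem}

\begin{proof}
Let $\langle z\rangle$ act cocompactly on the convex subcomplex $Y$. Each member of $\cH(z)$ meets $Y$ in a nonempty compact set, and $\langle z\rangle$ permutes $\cH(z)$ freely, with orbit representatives $H_1,\ldots,H_n$. For $g\in C_G(z)$, write $gH_i=z^{b_i(g)}H_{\sigma(i)}$. Then $\chi_z(g)=\frac1n\sum_ib_i(g)$ is a homomorphism. Some power $g^r$ preserves every orbit. Distances between members of $\cH(z)$ are realised in $Y$ and preserved by $g$, so the integers $b_i(g^r)$ all coincide.

Suppose that $\chi_z(z')\neq0$. For each $H\in\cH(z)$, a power of $z'$ maps a halfspace of $H$ properly into itself, so $\cH(z)\subset\cH(z')$. Let $Y'$ be a cocompact convex subcomplex for $z'$. Its projection to $Y$ is then unbounded, and lies within bounded distance of $Y'$. By properness, $z$ and $z'$ have a common nontrivial power.
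\end{proof}

In particular, commuting elements of distinct lines are linearly independent. Call a virtually abelian subgroup \emph{framed} if it has a finite-index abelian subgroup generated by convex elements. A framed subgroup of rank $n$ contains exactly $n$ lines.

\begin{lem}[Bounded overlap]\label{lem:overlap}
Let $G\curvearrowright X$ be special, and let $\cL$ be a union of finitely many orbits of lines. There is $B\geq1$ such that the following hold for all $\ell,\ell'\in\cL$.
\begin{enumerate}
\item A hyperplane crossing more than $B$ members of $\cH(\ell)$ crosses all of them, and is stabilised by every $z\in\ell$.
\item If $\ell\neq\ell'$, then $|\cH(\ell)\cap\cH(\ell')|\leq B$.
\end{enumerate}
\end{lem}

\begin{proof}
We work in the universal cover of the Salvetti complex, whose vertices are the elements of the Artin group. By unique roots, the elements of $\ell$, together with $1$, form a cyclic group $\langle z\rangle$. Lemma~\ref{lem:core} gives a cocompact convex subcomplex $Y$ for $z$ whose set of hyperplanes is $\cH(\ell)$. Let $\Sigma$ be the set of labels of edges of $Y$. Every hyperplane of $Y$ is compact and separates the two ends of $Y$. Hence any convex subcomplex of $Y$ with sufficiently many hyperplanes contains every label in $\Sigma$. All bounds are uniform over $\cL$.

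(1) Suppose that $H$ crosses sufficiently many members of $\cH(\ell)$. Then $H\notin\cH(\ell)$, and the hyperplanes of $Y$ crossing $H$ realise every label in $\Sigma$. They also cross each hyperplane separating $Y$ from $N(H)$. So $H$ is dual to an edge $(yh,yhs)$ with $y\in Y$, where the generator $s$ and all letters of $h$ are adjacent to all of $\Sigma$ in the defining graph. It follows that $H$ is dual to $(y'h,y'hs)$ for every $y'\in Y$. This proves (1).

(2) Choose $z'$, $Y'$ and $\Sigma'$ for $\ell'$ in the same way, and suppose that $Y$ and $Y'$ share many hyperplanes. As in (1), the letters of the word $h$ read along a shortest path from $Y'$ to $Y$ are adjacent to all of $\Sigma'$. Thus $Y'h$ is a $z'$--invariant convex copy of $Y'$ that has the same hyperplanes and meets $Y$. By the Helly property, every shared hyperplane crosses $Y\cap Y'h$, so this intersection has many vertices. Fix one of them, $x$. Each of the others can be written as $z^ixc=z'^jxc'$, with $c$ and $c'$ of bounded length. Two vertices with the same pair $(c,c')$ give a common nontrivial power of $z$ and $z'$.
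\end{proof}

\section{Folding walls}\label{sec:folding}
In this section, $G\curvearrowright X$ is special and $\cL$ is a union of finitely many orbits of lines. We fix a \emph{length function}: a conjugation-invariant assignment of $|z|\in\Q_{>0}$ to the elements of lines in $\cL$, with $|z^n|=|n||z|$. A framed subgroup is \emph{$\cL$--framed} if all of its lines belong to $\cL$.

\begin{prop}[Recubulation]\label{prop:recub}
There are a finite-index subgroup $G_0\leq G$, a special cubulation $G_0\curvearrowright X_0$, and an integer $m\geq1$ with the following properties.
\begin{enumerate}
\item If $z\in G_0$ belongs to a line in $\cL$, then $z$ has translation length $m|z|$ on $X_0$.
\item The hyperplanes of $X_0$ are partitioned into $G_0$--invariant \emph{families}, each consisting of pairwise disjoint hyperplanes. For each $z$ as in (1), all hyperplanes cutting $z$ belong to one family.
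\item If $A$ is $\cL$--framed of rank $n$, then $A\cap G_0$ acts by translations on a convex subcomplex $\Pi_A\subset X_0$ isomorphic to the standard tiling of $\R^n$. The lines of $A$ are the coordinate directions.
\end{enumerate}
\end{prop}

\subsection{Turns}
Let $B$ be as in Lemma~\ref{lem:overlap}, and let $K=4B+4$. Let $T$ be the tree dual to a $G$--orbit of hyperplanes. If the elements of $\ell\in\cL$ are hyperbolic on $T$, let $\alpha_\ell$ be their axis. The axes of distinct lines share at most $B$ edges.

There are finitely many $G$--orbits of segments of such axes with fewer than $K$ edges, and hyperplane stabilisers are separable. We can therefore choose a finite-index normal subgroup $G_1\leq G$ so that, in every such $T$, the edges of any such segment lie in distinct $G_1$--orbits.

\begin{cons}[Folded walls]\label{cons:walls}
Let $\cO$ be a $G_1$--orbit of edges of $T$. A \emph{turn} of $\ell$ in $\cO$ is a segment of $\alpha_\ell$ joining two consecutive edges of $\alpha_\ell$ that belong to $\cO$, with both of these edges included. A turn has at least $K$ edges. It \emph{joins} the two halfspaces that are bounded by its end edges and contain the rest of the turn.

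Let $\cM\subset\cL$ be $G_1$--invariant. The turns of lines in $\cM$ generate an equivalence relation on the halfspaces bounded by members of $\cO$. We call its classes \emph{$\cM$--classes}. A class $\cE$ defines a wall $W(\cE)$ in $X^{(0)}$, with sides
$$\bigcap_{\hs\in\cE}\hs\qquad\text{and}\qquad\bigcup_{\hs\in\cE}\hs^*.$$
Let $\partial\cE$ be the set of hyperplanes bounding members of $\cE$.
\end{cons}

Let $T_\cO$ be the tree dual to $\cO$. The members of $\partial\cE$ are edges at a single vertex of $T_\cO$, which we call the \emph{base} of $\cE$. The members of $\cE$ are the halfspaces of these edges that contain the base. We will use the following observation repeatedly.

\begin{enumerate}
\item[$(\dagger)$] If $H\neq H''$ belong to $\partial\cE$, then there is a turn $\sigma$ of a line in $\cM$, from $H$ to some $H'\in\partial\cE$, such that the geodesic of $T$ from $H$ to $H''$ begins with all but the last $B$ edges of $\sigma$.
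\end{enumerate}

To see this, take a shortest chain of turns from $H$ to $H''$. A halfspace is joined by at most one turn of any given line, so consecutive turns belong to distinct lines, and overlap in at most $B$ edges. Since $K>2B$, cancelling these overlaps leaves a geodesic.

\begin{lem}[Folded walls are convex]\label{lem:convex-walls}
The convex hull $Z(\cE)$ of $\bigcup_{H\in\partial\cE}N(H)$ lies in a uniformly bounded neighbourhood of this union. The stabiliser of $W(\cE)$ in $G_1$ acts cocompactly on $Z(\cE)$.
\end{lem}

\begin{proof}
There are finitely many orbits of turns. Let $\delta$ bound the distance in $X$ between the carriers of the two end hyperplanes of a turn.

Let $y$ be a vertex of $Z(\cE)$, and choose $H\in\partial\cE$ closest to $\pi_T(y)$ in $T$. Let $U_1,\ldots,U_n$ be a nested chain of hyperplanes separating $N(H)$ from $y$, with $U_n$ nearest to $y$. It suffices to show that $n\leq\delta$.

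Since $y\in Z(\cE)$, there are $H''\in\partial\cE$ and a vertex $y'\in N(H'')$ on the same side of $U_n$ as $y$. Note that $H''\neq H$. Let $\sigma$ and $H'$ be given by $(\dagger)$. By the choice of $H$, the projection of $\pi_T(y)$ to $\sigma$ is not beyond the midpoint of $\sigma$. Consider the edges in the second half of $\sigma$, omitting the last $B$. There are more than $B$ of them, and each separates $\{y\}\cup N(H)$ from $\{y'\}\cup N(H')$. Let $J$ be the last of them.

Each $U_i$ separates $y$ from $N(H)$, so it meets the near side of all these hyperplanes. If $U_i$ crossed $J$, it would cross all of them. It would then cross $H$ by Lemma~\ref{lem:overlap}.(1), which is impossible. Hence the far side of $J$ lies in a single halfspace of $U_i$, namely the one containing $y'$. So $U_i$ separates $N(H)$ from $N(H')$, and $n\leq\delta$.

The equivalence relation is $G_1$--invariant, so any element of $G_1$ taking one member of $\cE$ to another preserves $\cE$. Thus the stabiliser of $\cE$ acts cocompactly on the union of the carriers, and hence on $Z(\cE)$. The stabiliser of $W(\cE)$ contains it and also preserves $Z(\cE)$.
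\end{proof}

\begin{lem}[Which lines are cut]\label{lem:cut}
Let $z\in\ell\cap G_1$, where $\ell\in\cL$. If $\ell\in\cM$, then no $\cM$--class gives a wall cutting $z$. If $\ell\notin\cM$, then the two halfspaces joined by any turn of $\ell$ in $\cO$ lie in different $\cM$--classes, and the classes arising in this way are exactly those whose walls cut $z$.
\end{lem}

\begin{proof}
The wall $W(\cE)$ cuts $z$ exactly when $z$ has an axis in $T_\cO$ through the base of $\cE$, and $\cE$ contains just one of the two halfspaces joined by the corresponding turn. If $\ell\in\cM$, these halfspaces are equivalent. Conversely, if they are equivalent, then $(\dagger)$ shows that the turn shares more than $B$ edges with the axis of a line in $\cM$. Hence $\ell\in\cM$.
\end{proof}

\subsection{The new cubulation}

\begin{proof}[Proof of Proposition \ref{prop:recub}]
For each $\ell\in\cL$, choose an orbit $\cO(\ell)$ meeting $\cH(\ell)$, depending only on the $G_1$--orbit of $\ell$. For $z\in\ell\cap G_1$, let $n(z)$ be the translation length of $z$ on $T_{\cO(\ell)}$. The positive rational number $r(\ell)=|z|/(2n(z))$ depends only on the $G_1$--orbit of $\ell$. Choose $m$ so that every $mr(\ell)$ is an integer, and choose $S\geq1$ at least as large as all these integers. For each $G_1$--orbit $\cO$ of hyperplanes and each $1\leq s\leq S$, put
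$$\cM(\cO,s)=\cL-\{\ell:\cO(\ell)=\cO\text{ and }s\leq mr(\ell)\}.$$

We use the walls $W(\cE)$, where $\cE$ ranges over the $\cM(\cO,s)$--classes in $\cO$, for all $\cO$ and $s$. The \emph{multiplicity} of a wall is the number of triples $(\cO,s,\cE)$ that define it. Each edge of $X$ crosses at most $2S$ walls, so we have a wallspace. Let $X_1$ be the dual cube complex. Obtain $X_0$ by subdividing $X_1$, replacing each hyperplane by as many parallel copies as its multiplicity.

\textbf{Cocompactness.} Suppose that a hyperplane $J$ separates $Z(\cE)$ from $Z(\cE')$. One halfspace of $J$ then lies in a side of $W(\cE)$, and the other lies in a side of $W(\cE')$. So these walls do not cross. By the Helly property, pairwise crossing walls therefore have hulls with a common vertex. By Lemma~\ref{lem:convex-walls}, each vertex lies in boundedly many hulls. Hence there are finitely many $G_1$--orbits of collections of pairwise crossing walls, and $G_1$ acts cocompactly on $X_1$.

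\textbf{Freeness.} Since $G_1$ is torsion-free, it suffices to show that every $g\in G_1-\{1\}$ is cut by a wall. The element $g$ has an axis $\gamma$ in one of the trees $T$.

First suppose that some segment of $\gamma$ with $K-B$ edges lies in no $\alpha_\ell$. Let $H$ be its first edge, let $\hs$ be the halfspace of $H$ containing the forward ray, and let $\cE$ be a class containing $\hs$. By $(\dagger)$, the forward ray crosses no other member of $\partial\cE$. The backward ray lies in $\hs^*$. So $W(\cE)$ cuts $g$.

Otherwise, each such segment lies in some $\alpha_\ell$. Consecutive segments share more than $B$ edges, so $\gamma=\alpha_\ell$ for a single $\ell$. Lemma~\ref{lem:overlap}.(2) gives $g\ell=\ell$, so $g^2$ commutes with an element $z\in\ell\cap G_1$. Since $g$ translates along $\gamma$, Lemma~\ref{lem:chi} shows that a power of $g$ acts on $\cH(\ell)$ as a nonzero power of $z$. Thus $g$ and $z$ have the same axis in $T_{\cO(\ell)}$. By Lemma~\ref{lem:cut}, some wall from $\cO(\ell)$ cuts $z$, and hence cuts $g$.

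\textbf{Specialness.} By Lemma~\ref{lem:convex-walls}, the hyperplane stabilisers of $X_0$ are convex with respect to $X$. The two parts of Theorem~\ref{thm:sep} give a finite-index subgroup $G_0\leq G_1$ acting specially on $X_0$.

\textbf{Lengths and families.} A family consists of the hyperplanes that come from one orbit $\cO$. Consider two classes in $\cO$. If they have the same base, they are nested or disjoint, because $\cM(\cO,s)$ increases with $s$. If they have different bases, then $T_\cO$ is covered by the branch at each base containing the other base, and each of these branches lies in one side of the corresponding wall. In both cases the walls do not cross.

By Lemma~\ref{lem:cut}, an element $z\in\ell\cap G_0$ is cut only by walls from $\cO(\ell)$. Counted with multiplicity, these form $2n(z)\cdot mr(\ell)=m|z|$ orbits under $\langle z\rangle$. This proves (1) and (2).

\textbf{Flats.} Let $z_1,\ldots,z_n\in A\cap G_0$ represent the lines of $A$. Let $i\neq j$. By Lemma~\ref{lem:chi}, a power of $z_j$ fixes every member of $\cH(z_i)$ in $X$, and hence preserves both sides of every wall cutting $z_i$. It follows that each wall cutting $z_i$ crosses each wall cutting $z_j$: for large, sufficiently divisible $k$, the four points $z_i^{\pm k}z_j^{\pm k}x$ lie in the four quadrants.

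Apply Lemma~\ref{lem:core} to the abelian group $A\cap G_0$ acting on $X_0$. The hyperplanes of the resulting convex subcomplex form $n$ bi-infinite nested sequences, and members of different sequences cross. So the subcomplex is the standard tiling of $\R^n$. The group $A\cap G_0$ commutes with each $z_i$, so it acts by translations.
\end{proof}

\subsection{Finite covers}
Let $A$ be $\cL$--framed, and let $z_1,\ldots,z_n\in A$ be commuting representatives of its lines. For sufficiently divisible $P$, put
$$A[P]=\big\langle z_1^{P/|z_1|},\ldots,z_n^{P/|z_n|}\big\rangle.$$
Any two choices of representatives give the same subgroup once $P$ is sufficiently divisible. The next result is related to Shepherd's theorem on commanding convex elements \cite[Thm.~1.2]{She}. We also need control of the hyperplanes.

\begin{prop}[Prescribed tori]\label{prop:covers}
Let $G_0$, $X_0$ and $m$ satisfy the conclusion of Proposition~\ref{prop:recub}. Let $G'\leq G_0$ have finite index, and fix finitely many $G$--conjugacy classes of $\cL$--framed subgroups $A$. For all sufficiently divisible $P$, there is a finite-index subgroup $G''\leq G'$ such that, for each such $A$:
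\begin{enumerate}
\item $G''\cap A=A[P]$;
\item two hyperplanes of $\Pi_A$ lie in the same $G''$--orbit only if they lie in the same $A[P]$--orbit.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cT$ be the tree dual to a family, and let $\Theta=G'\backslash\cT$. Consecutive edges on the axis in $\cT$ of a line in $\cL$ are contacting hyperplanes, so they lie in different orbits. Each such axis therefore covers a primitive immersed cycle in the finite graph $\Theta$. Let $c_1,\ldots,c_r$ be the cycles that arise, taken up to rotation and reversal.

Free groups are omnipotent \cite{Wis00}: there is $\kappa$ such that, for all positive integers $e_1,\ldots,e_r$, some finite quotient of $\pi_1\Theta$ gives each $c_i$ order $\kappa e_i$. By M.~Hall's theorem, there is also a fixed finite regular cover of $\Theta$ in which all elevations of all the $c_i$ embed. We combine these covers. For sufficiently divisible $P$, we obtain a finite regular cover $\widehat\Theta\to\Theta$ in which every elevation of every $c_i$ is an embedded cycle of length exactly $mP$.

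Let $G_\cT\leq G'$ be the preimage of $\pi_1\widehat\Theta$, so that $G_\cT\backslash\cT=\widehat\Theta$. Let $G''$ be the intersection of the $G_\cT$ over all families.

A generator $z_i^{P/|z_i|}$ of $A[P]$ is either elliptic on $\cT$ or translates by $mP$. In both cases it lies in $G_\cT$. Hence $A[P]\leq G''$. Conversely, two hyperplanes of $\Pi_A$ in the same $G''$--orbit belong to one family, so they cut the same $z_i$. They are a multiple of $mP$ apart, because the cycles in $\widehat\Theta$ are embedded. This proves (2). It also shows that $G''\cap A$ translates $\Pi_A$ by vectors in $mP\Z^n$, and (1) follows since the action is free.
\end{proof}

\section{Graphs of groups with abelian edge groups}\label{sec:abelian}
We use Hrushovski's theorem \cite{Hru}: every finite graph $\Lambda$ is an induced subgraph of a finite graph $\widehat\Lambda$, such that every isomorphism between induced subgraphs of $\Lambda$ extends to an automorphism of $\widehat\Lambda$. For its connection with special cube complexes, see also \cite{AW}.

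\begin{thm}[Abelian edge groups]\label{thm:abelian}
Let $G$ split as a finite graph of groups in which each vertex group has a virtually special cubulation. Suppose that each edge group has a finite-index abelian subgroup generated by elements that are convex on both sides. Then $G$ is virtually compact special if and only if it is balanced.
\end{thm}

\begin{proof}
Virtually cubulated groups are balanced, by comparison of translation lengths. Conversely, suppose that $G$ is balanced, and let $T$ be the Bass-Serre tree.

Each edge group $G_e$ is framed on both sides, with the same lines. In each $G$--orbit of commensurability classes containing such a line, give one element length $1$. Since $G$ is balanced, this extends to a $G$--invariant length function. For a vertex $v$, let $\cL_v$ consist of the lines of the groups $G_e$, over all edges $e$ of $T$ at $v$.

\textbf{Vertex spaces.} For one vertex $v$ in each orbit, apply Proposition~\ref{prop:recub} to a special finite-index subgroup of $G_v$ and to $\cL_v$. This gives a finite-index subgroup $G_v^0$ acting specially on a complex $X_v$. By subdividing, we may assume that the constant $m$ is the same for all $v$.

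For each edge $e$ at $v$, choose a flat $\Pi_e\subset X_v$ for $G_e\cap G_v^0$, and make these choices $G_v^0$--equivariantly. Form $X_v^+$ by attaching each $\Pi_e\times[0,1]$ along $\Pi_e\times\{0\}$. This is a cubulation of $G_v^0$ whose hyperplane stabilisers are convex with respect to $X_v$. By Theorem~\ref{thm:sep}, a finite-index subgroup $G_v'\leq G_v^0$ acts specially on $X_v^+$.

Apply Proposition~\ref{prop:covers} to each $G_v'$, with the same $P$ for all $v$. Let $K_v$ be the normal core in $G_v$ of the resulting subgroup. The length function and the set of edges at $v$ are $G_v$--invariant. Hence $K_v\cap G_e=G_e[P]$ for every $e$ at $v$, and Proposition~\ref{prop:covers}.(2) still holds for $K_v$.

\textbf{Gluing.} The finite groups $G_v/K_v$ and $G_e/G_e[P]$ form a graph of groups. Its fundamental group is a virtually free quotient of $G$. Let $\dot G\leq G$ be the preimage of a free normal subgroup of finite index. The vertex stabilisers of $\dot G$ are the conjugates of the $K_v$, and its edge stabilisers are the conjugates of the $G_e[P]$.

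At each vertex of $\dot G\backslash T$, place a copy of the appropriate $K_v\backslash X_v^+$. At both ends of an edge $e$, the given generators of $G_e[P]$ act on the flat as coordinate translations of length $mP$. We can therefore identify the two copies of $(G_e[P]\backslash\Pi_e)\times[0,1]$, reversing the interval. The result is a finite graph of spaces whose attaching maps are local isometries. It is a compact nonpositively curved cube complex with fundamental group $\dot G$. Its universal cover $C$ is a union of copies of the $X_v^+$, and the star of every vertex lies in one of these copies.

\textbf{Specialness.} For each vertex space $K_v\backslash X_v^+$, consider its crossing graph: the vertices are its hyperplanes, and crossing hyperplanes are adjacent. Let $\Lambda$ be the disjoint union of these graphs.

Consider an edge cylinder $(G_e[P]\backslash\Pi_e)\times[0,1]$. By Proposition~\ref{prop:covers}.(2), its hyperplanes extend to distinct hyperplanes in each adjacent vertex space. Two of them that do not cross in the cylinder cut the same line. They therefore belong to one family, and do not cross in the vertex space either. So the crossing graph of the cylinder is an induced subgraph of $\Lambda$ at each end, and $e$ defines an isomorphism between two induced subgraphs of $\Lambda$.

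Let $\widehat\Lambda$ be given by Hrushovski's theorem. Take two colours for each vertex of $\widehat\Lambda$. Let $\Omega=\{\pm1\}^{\widehat\Lambda}\rtimes\operatorname{Aut}(\widehat\Lambda)$, which acts on the colours. After co-orienting the hyperplanes of the vertex spaces, each $X_v^+$ has a tautological colouring. For each edge $e$ of $\dot G\backslash T$, some $\omega_e\in\Omega$ carries the colouring of the cylinder at one end to its colouring at the other end.

Colour one copy of $X_v^+$ in $C$ tautologically, and propagate along $T$ using the $\omega_e$. The colourings agree on overlaps. The resulting colouring of $C$ is equivariant for the homomorphism $\dot G\to\pi_1(\dot G\backslash T)\to\Omega$ defined by the $\omega_e$. On each copy of $X_v^+$, it is the tautological colouring followed by an element of $\Omega$.

Each $K_v\curvearrowright X_v^+$ is special, and $\Lambda$ is induced in $\widehat\Lambda$. Hence crossing hyperplanes of $C$ have adjacent colours, while osculating hyperplanes have distinct, non-adjacent colours. Lemma~\ref{lem:colour} completes the proof.
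\end{proof}

\section{Acylindrical cyclic splittings}\label{sec:cyclic}

\subsection{Attaching a flat along its diagonal}
For $k\geq2$ and $N\geq1$, let
$$A_N=\{(n_1,\ldots,n_k)\in\Z^k: n_i\equiv n_j\bmod N\text{ for all }i,j\}.$$
This group is generated by $(1,\ldots,1)$ and the elements $u_i=Ne_i$, where $e_1,\ldots,e_k$ is the standard basis.

\begin{prop}\label{prop:flat}
Let $G$ be torsion-free, with a virtually special cubulation $X$. Let $\langle q\rangle\leq G$ be an infinite cyclic subgroup equal to its commensurator. For all sufficiently divisible $N$, the group
$$G_N=G*_{q=(1,\ldots,1)}A_N$$
has a virtually special cubulation in which $u_1,\ldots,u_k$ are convex. Every convex element of $G$ with no nontrivial power conjugate into $\langle q\rangle$ remains convex.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:decomp}, $q$ is convex. Choose a nontrivial power $z$ of $q$ that lies in a special finite-index subgroup, and let $B$ be as in Lemma~\ref{lem:overlap}.

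\textbf{A thick axis.} A hyperplane crossing more than $B$ members of $\cH(q)$ is $z$--invariant. Projecting a fixed basepoint to its carrier gives a vertex that $z$ moves a uniformly bounded distance. Such vertices form finitely many orbits under $C_G(z)=\langle q\rangle$. Hence there are only finitely many such hyperplanes. Choose a convex subcomplex $Y$ that is crossed by all of them and on which $\langle q\rangle$ acts cocompactly. Let $\cY$ be the set of translates of $Y$. There is $\theta$ such that:
\begin{enumerate}[(a)]
\item a hyperplane that does not cross $Y$ crosses at most $\theta$ hyperplanes of $Y$;
\item distinct members of $\cY$ share at most $\theta$ hyperplanes.
\end{enumerate}
Indeed, any convex subcomplex of $Y$ of large diameter is crossed by more than $B$ members of $\cH(q)$, and this gives (a). By (a), disjoint members of $\cY$ share boundedly many hyperplanes. The members of $\cY-\{Y\}$ that meet $Y$ form finitely many $\langle q\rangle$--orbits. Each of them meets $Y$ in a compact set, since $\langle q\rangle$ is malnormal. This gives (b), after enlarging $\theta$.

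\textbf{The complex $D$.} Call two hyperplanes \emph{linked} if they cross a common member of $\cY$. Order the pairs $(\hs,i)$, where $\hs$ is a halfspace of $X$ and $1\leq i\leq k$, as follows. Put $(\hs,i)<(\hs',j)$ if $\hs\subsetneq\hs'$, and either $i=j$ or the bounding hyperplanes are not linked. This relation is transitive, because a hyperplane separating two hyperplanes of $Y$ crosses $Y$.

Let $D$ be the CAT(0) cube complex dual to this system of halfspaces, chosen to contain the diagonal copy of $X^{(0)}$. It is the full subcomplex of $X^k$ on the vertices $x=(x_1,\ldots,x_k)$ such that, for all $i,j$, any two disjoint hyperplanes separating $x_i$ from $x_j$ are linked. Its hyperplanes are the pairs $(H,i)$. Two of them, $(H,i)$ and $(H',j)$, cross exactly when one of the following holds:
\begin{itemize}
\item $H$ and $H'$ cross;
\item $i\neq j$, and $H,H'$ are equal or linked.
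\end{itemize}
The group $G$ acts diagonally on $D$. For each convex $Z\subset X$, the subcomplex $Z^k\cap D$ is convex in $D$. For $Y'\in\cY$, we have $Y'^k\subset D$. Define the \emph{spread} of $x$ to be $\max_{i,j}d(x_i,x_j)$.

\textbf{Vertices of large spread.} We claim that there is $R$ such that each vertex of spread greater than $R$ lies in exactly one $Y'^k$, together with its entire star in $D$.

First suppose that $x_i$ and $x_j$ are separated by a nested chain of more than $2\theta+1$ hyperplanes. The two extreme ones are linked, so after translating we may assume that the whole chain crosses $Y$. We show that $x_i\in Y$; by symmetry, also $x_j\in Y$.

Otherwise some hyperplane $U$ separates $x_i$ from $Y$. By (a), more than $\theta$ members of the chain are disjoint from $U$, and they lie on the same side of $U$ as $Y$. They separate $x_i$ from $x_j$, so $x_j$ lies on that side as well. Thus $U$ separates $x_i$ from $x_j$. Hence $U$ is linked, through some $Y'$, to whichever of these members is nearest to $x_j$. Then $Y'$ is crossed by all of them, so $Y'=Y$ by (b). This contradicts the choice of $U$.

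Now let $x$ have large spread, realised by $x_1,x_2\in Y$. Any other coordinate $x_i$ is far from one of them, say $x_1$, so $x_i$ and $x_1$ lie in some $Y'$. If $Y'\neq Y$, then (b) shows that the gate of $x_i$ in $Y$ is within $\theta$ of $x_1$. So $x_i$ is also far from $x_2$, and both lie in some $Y''$. If $Y''\neq Y$ as well, then the gate is also within $\theta$ of $x_2$, which is absurd. Hence $x\in Y^k$.

The subcomplex $Y$ is unique by (b). The same argument applies to the neighbours of $x$, and by (b) it gives the same $Y$. Since $Y^k$ is convex, the claim follows. We call a vertex \emph{deep} if its spread exceeds $R$, and \emph{shallow} otherwise.

\textbf{The complex $C$.} Let $(n_1,\ldots,n_k)\in A_N$ act on $Y^k$ as $(q^{n_1},\ldots,q^{n_k})$. This action is proper and cocompact, and it extends the diagonal action of $q$. For large $N$, every element of $A_N-\langle q\rangle$ sends the shallow vertices of $Y^k$ to deep ones.

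Following the Bass-Serre tree of $G_N$, glue copies of $D$ indexed by $G_N/G$ along copies of $Y^k$ indexed by $G_N/A_N$. We insert no mapping cylinders. The gluings are along convex subcomplexes, so the result $C$ is CAT(0), and each copy of $D$ is convex in it.

Suppose that a vertex $p$ is shallow in a copy $D_0$ of $D$. Let $D_1$ be another copy, glued to $D_0$ along a copy of $Y^k$ containing $p$. Then $p$ is deep in $D_1$. So $D_1$ contributes no further cubes at $p$, and $p$ lies in no further gluing locus of $D_1$. Hence $D_0$ contains the star of $p$, and it is the only copy in which $p$ is shallow. If instead $p$ is deep in every copy containing it, then $p$ and its star lie in a unique copy of $Y^k$.

It follows that $C$ is locally finite, that every star lies in a copy of $D$, and that vertex stabilisers are finite. There are finitely many $G$--orbits of shallow vertices in $D$, and finitely many $A_N$--orbits of vertices in $Y^k$. Thus $C$ is a cubulation of $G_N$.

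\textbf{Convex elements.} The element $u_i$ acts cocompactly on a copy of the $i$th factor of $Y^k$, so it is convex. Let $g\in G$ act cocompactly on a convex $Z\subset X$, and suppose that no nontrivial power of $g$ is conjugate into $\langle q\rangle$. The members of $\cY$ that meet $Z$ form finitely many $\langle g\rangle$--orbits, and each meets $Z$ in a compact set. By the claim, the vertices of $Z^k\cap D$ have bounded spread. So $\langle g\rangle$ acts cocompactly on this convex subcomplex.

\textbf{Specialness.} Fix hyperplanes $H,H'$ of $X$, with stabilisers $S,S'$. The set of $g\in G$ such that $gH'$ equals or crosses $H$ is a finite union of double cosets $SaS'$. The set of $g$ such that $gH'$ is linked to $H$ is a finite union of sets $Sa\langle q\rangle bS'$. Both sets are separable, by Theorem~\ref{thm:sep}.

There are finitely many orbits of pairs of hyperplanes whose carriers are at distance at most $R$. We can therefore choose a finite-index normal subgroup $G'\leq G$, acting specially on $X$, with the following property. If the carriers of $H,H'$ are within distance $R$, and $H,H'$ are not equal, crossing or linked, then the same is true of $H$ and $gH'$ for all $g\in G'$.

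Give the halfspace $(\hs,i)$ of $D$ the colour $(G'\hs,i)$. Choose $N$ so that $q^N\in G'$. The map $G\to G/G'$ extends to $G_N$ by sending $(n_1,\ldots,n_k)$ to the class of $q^{n_1}$. The action of $A_N$ on the halfspaces of $Y^k$ is compatible with the resulting action on the colours. Hence the colouring extends equivariantly to $C$. Every star lies in a copy of $D$, and $G_N$ acts on the colours through $G$. So it suffices to check the hypotheses of Lemma~\ref{lem:colour} in $D$.

Let $(H,i)$ and $(H',j)$ contact at a vertex $x$. If $i=j$, then $H$ and $H'$ contact in $X$, and both conditions follow from specialness of $G'\curvearrowright X$. If $i\neq j$, the colours are distinct. Suppose in addition that the two hyperplanes osculate. Then $H,H'$ are not equal, crossing or linked. In particular $x$ is shallow, so their carriers are within distance $R$. By the choice of $G'$, no crossing pair has the same two colours.
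\end{proof}

\subsection{The combination theorem}
A splitting is \emph{acylindrical} if all sufficiently long segments of the Bass-Serre tree have finite pointwise stabilisers.

\begin{thm}[Cyclic edge groups]\label{thm:cyclic}
Let $G$ split as a finite, acylindrical graph of virtually compact special groups with infinite cyclic edge groups. Then $G$ is virtually compact special.
\end{thm}

\begin{proof}
We first show that $G$ is balanced. Suppose that $gz^mg^{-1}=z^n$, where $z$ has infinite order and $m,n\neq0$. If $z$ is hyperbolic on the Bass-Serre tree, compare translation lengths. Otherwise, the points fixed by nontrivial powers of $z$ form a bounded $g$--invariant subtree. So $g$ and a power of $z$ lie in a common vertex group, which is balanced.

\textbf{Sliding edges.} A \emph{cylinder} is a maximal set of edges with commensurable stabilisers. It is a subtree, and it is bounded by acylindricity. Its stabiliser therefore fixes one of its vertices. Choose such a vertex equivariantly in each cylinder, and call it the \emph{centre}.

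Replace each cylinder by the star joining its centre to its other vertices. This gives a new tree $T$ with the same vertices and the same edge stabilisers. Each edge $e$ now has a centre end and a \emph{leaf} end. If $v$ is the leaf end, then
\begin{enumerate}
\item[$(\ddagger)$] $G_e$ equals its commensurator in $G_v$, and no other edge at $v$ has stabiliser commensurable with $G_e$.
\end{enumerate}
Property $(\ddagger)$ passes to finite-index subgroups of $G$. Write $G_e=\langle a_e\rangle$.

\textbf{Making the vertex groups special.} For one vertex $v$ in each orbit, let $G_v^0\leq G_v$ be a finite-index normal subgroup with a special cubulation. For each edge $e$ at $v$, use Lemma~\ref{lem:decomp} to write a power of $a_e$ as a product of commuting convex elements $z_1,\ldots,z_k\in G_v^0$. Make these choices $G_v^0$--equivariantly, and let $\cL_v$ be the set of lines that occur. If $v$ is the leaf end of $e$, then $(\ddagger)$ shows that $k=1$, and that this line occurs for no other edge at $v$.

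Give the lines that occur at centre ends their translation lengths. At the centre end $c$ of $e$, write $a_e=\sum_ir_iz_i$ with $r_i\in\Q$. Let $w(e)\in\Q_{>0}$ generate the additive group spanned by the numbers $r_i|z_i|$, taken over all edges in the $G_c$--orbit of $e$. There are finitely many such numbers. At the leaf end of $e$, put $|a_e|=w(e)$.

Apply Propositions~\ref{prop:recub} and~\ref{prop:covers} to each $G_v^0$, with the same $P$, and with the framed subgroups $\langle G_e\cap G_v^0,z_1,\ldots,z_k\rangle$. Let $K_v$ be the normal core in $G_v$ of the resulting subgroup. At the centre end, $a_e^n\in K_c$ exactly when all the numbers $nr_i|z_i|$ just considered are multiples of $P$. At the leaf end, $a_e^n\in K_v$ exactly when $nw(e)$ is a multiple of $P$. So at both ends, the intersection with $G_e$ is $\langle a_e^{P/w(e)}\rangle$.

As in the proof of Theorem~\ref{thm:abelian}, a finite-index subgroup of $G$ has the conjugates of the $K_v$ as its vertex stabilisers. We may therefore assume that every $G_v$ has a special cubulation.

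\textbf{Enlarging the edge groups.} Take one edge $e$ from each orbit, with centre end $c$ and leaf end $v$. By Lemma~\ref{lem:decomp}, $a_e$ is convex in $G_v$. In $G_c$, write $a_e^n=z_1\cdots z_k$ as in the same lemma. If $k=1$, then $a_e$ is convex on both sides, and we leave $e$ unchanged.

Suppose that $k\geq2$. By unique roots, $a_e$ commutes with each $z_i$. For $N$ a multiple of $n$, the assignments
$$(1,\ldots,1)\mapsto a_e,\qquad u_i\mapsto z_i^{N/n}$$
embed $A_N$ in $G_c$. Replace the edge group by $A_N$, and replace $G_v$ by $G_v*_{\langle a_e\rangle}A_N$. This does not change the fundamental group of the graph of groups, even if $e$ projects to a loop. For sufficiently divisible $N$, Proposition~\ref{prop:flat} gives the enlarged vertex group a virtually special cubulation in which the $u_i$ are convex.

We treat these edges one at a time. An element of $G_v$ with no nontrivial power conjugate into $\langle a_e\rangle$ has all its nontrivial powers fixing a unique vertex in the Bass-Serre tree of $G_v*_{\langle a_e\rangle}A_N$. So $(\ddagger)$ persists for the other edges with leaf end $v$.

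Proposition~\ref{prop:flat} also preserves convexity of all elements that we need at $v$. Indeed, each of these is either a generator of a different edge group, or has a noncyclic centraliser. By $(\ddagger)$, none has a nontrivial power conjugate into $\langle a_e\rangle$.

The final graph of groups satisfies the hypotheses of Theorem~\ref{thm:abelian}, and its fundamental group is balanced.
\end{proof}

\section{Applications to mapping tori}\label{sec:tori}
Let $G=F\rtimes_\Phi\langle t\rangle$. This group is torsion-free and has cohomological dimension at most $2$. It is also balanced. To see this, use the map $G\to\langle t\rangle$ for elements outside $F$, and use maximal roots for elements of $F$.

\subsection{The obstruction}
The argument here parallels the one for graph manifolds in \cite{HP}.

\begin{prop}\label{prop:necessary}
Let $\Phi\in\Out(F)$ be arbitrary. If a finite-index subgroup of $G$ has a cubulation, then $G$ is chargeless.
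\end{prop}

\begin{proof}
Let $G'\leq G$ be a cubulated normal subgroup of finite index. Let $z\in G'$ be singular, and choose $a,b\in C_{G'}(z)$ generating a nonabelian free group. Since $G$ contains no $\Z^3$, the subgroups $\langle z,a\rangle$ and $\langle z,b\rangle$ are highest, and hence convex. So their intersection $\langle z\rangle$ is convex. Thus all singular elements of $G'$ are convex, and Lemma~\ref{lem:chi} shows that $G'$ is chargeless.

Now let $z\in G$ be singular, and choose $n>0$ with $z^n\in G'$. Compose the transfer from $C_G(z)$ to $H_1(C_G(z)\cap G')$ with $\chi_{z^n}$. The value of this homomorphism on $g$ is a sum of values of $\chi_{z^n}$ on $C_G(z)$--conjugates of positive powers of $g$. It is therefore positive on $z$. It vanishes on each singular element of $C_G(z)$ that has no nontrivial power in $\langle z\rangle$.
\end{proof}

\subsection{The hierarchy}
Suppose that $\Phi$ grows polynomially, with degree $d$. A positive power of $\Phi$ acts unipotently on $H_1(F)$ \cite[Cor.~5.7.6]{BFH}. Passing to this power replaces $G$ by a finite-index subgroup. We use the following description of the unipotent case.

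\begin{prop}\label{prop:hierarchy}
Let $\Phi$ be unipotent and polynomially growing, with degree $d$.
\begin{enumerate}
\item If $d=0$, then $G\cong F\times\Z$.
\item If $d=1$, then $G$ acts cocompactly on a tree whose vertices are alternately black and white.
\begin{itemize}
\item A white vertex $w$ has stabiliser $F_w\times\langle t_w\rangle$, where $F_w\leq F$ is finitely generated and nonabelian, and $t_w\in Ft$.
\item A black vertex has valence at least $2$. Its stabiliser is isomorphic to $\Z^2$ and equals the stabiliser of each incident edge.
\item If $w,w'$ are distinct neighbours of a black vertex $b$, then $t_w$ and $t_{w'}$ generate a finite-index subgroup of $G_b$.
\end{itemize}
\item If $d\geq2$, then $G$ has an acylindrical splitting over infinite cyclic subgroups, whose vertex groups are mapping tori $F_v\rtimes\Z$ of unipotent polynomially growing automorphisms. The $F_v$ are the vertex groups of a free splitting of $F$, and the largest of the degrees is $d-1$.
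\end{enumerate}
\end{prop}

Part (2) comes from \cite[Prop.~5.2.2]{AM} and \cite{DT}; see \cite[Prop.~4.11]{HW}. Part (3) comes from \cite{Mac} and \cite[Prop.~2.5]{AHK}, and acylindricity is proved in \cite[Lem.~5.2]{KV}; see \cite[Sec.~4.2]{HW}. Iterating (3), we reach finitely many \emph{terminal subgroups} of degree at most one.

\begin{defn}[Charge equations]\label{defn:equations}
Let $d=1$, and suppose that every black vertex has valence $2$. Fix a white vertex $w$, and let $b_1,\ldots,b_r$ represent the $G_w$--orbits of its neighbours. Let $w_j$ be the other neighbour of $b_j$, and write $F\cap G_{b_j}=\langle p_j\rangle\leq F_w$. Then $t_{w_j}=p_j^{c_j}t_w$ for some integer $c_j\neq0$. The \emph{charge equations} at $w$ ask for a homomorphism $\psi:F_w\to\Q$ with
$$\psi(p_j)=1/c_j\qquad(1\leq j\leq r).$$
They are solvable exactly when $\sum_jn_j/c_j=0$ for every relation $\sum_jn_j[p_j]=0$ in $H_1(F_w)$.
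\end{defn}

\begin{thm}\label{thm:main}
Let $\Phi\in\Out(F)$ grow polynomially and let $G=F\rtimes_\Phi\Z$. The following are equivalent.
\begin{enumerate}
\item A finite-index subgroup of $G$ acts properly and cocompactly on a CAT(0) cube complex.
\item $G$ is virtually compact special.
\item $G$ is chargeless.
\item In each linearly growing terminal subgroup for a unipotent power of $\Phi$, every black vertex has valence $2$, and the charge equations are solvable at every white vertex.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (2) implies (1), and (1) implies (3) by Proposition~\ref{prop:necessary}.

\textbf{(3) implies (4).} Let $w$ be a white vertex for a terminal subgroup. The element $t_w$ is singular in $G$. So is $t_{w'}$, for each white vertex $w'$ at distance $2$ from $w$. Hence there is $\chi_w:G_w\to\Q$ with $\chi_w(t_w)=-1$ that vanishes on all these $t_{w'}$.

Suppose that a black neighbour $b$ of $w$ had two further neighbours $w',w''$. Then $\chi_w$ would vanish on the finite-index subgroup $\langle t_{w'},t_{w''}\rangle$ of $G_b$, and hence on $t_w$. So $b$ has valence $2$. The restriction of $\chi_w$ to $F_w$ solves the charge equations.

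\textbf{(4) implies (2).} We may assume that $\Phi$ is unipotent, and we induct on $d$. The case $d=0$ is clear.

Let $d=1$. At a white vertex $w$, extend a solution $\psi$ of the charge equations to $\chi_w:G_w\to\Q$ by setting $\chi_w(t_w)=-1$. Rescale $\chi_w$ to take integer values. Let $G_w$ act on the product of a Cayley tree of $F_w$ with $\R$, using the projection to $F_w$ on the first factor and $\chi_w$ on the second. The finite-index subgroup $\ker\chi_w\times\langle t_w\rangle$ acts as a product, so this is a virtually special cubulation. In it, $t_w$ is convex, and so is every nontrivial element of $\ker\chi_w$. The latter include the $t_{w'}$ with $w'$ at distance $2$ from $w$.

At a black vertex $b$ with neighbours $w,w'$, let $G_b$ act by translations on the tiled plane, with $t_w$ and $t_{w'}$ as the coordinate directions. Each edge group is now virtually generated by two elements that are convex on both sides. Theorem~\ref{thm:abelian} applies.

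If $d\geq2$, the vertex groups in Proposition~\ref{prop:hierarchy}.(3) are virtually compact special by induction. Theorem~\ref{thm:cyclic} applies.
\end{proof}

\subsection{Fast automorphisms and examples}

\begin{cor}[Fast mapping tori]\label{cor:fast}
If $\Phi$ grows polynomially with degree $\rk(F)-1$, then $G$ is virtually compact special. Consequently, in the model of \cite[Sec.~7.1]{HW}, a random unipotent polynomially growing automorphism asymptotically almost surely has a virtually compact special mapping torus.
\end{cor}

\begin{proof}
We may assume that $\Phi$ is unipotent, and we induct on $d$. The case $d=0$ is trivial. If $d=1$, then $\rk(F)=2$, and
$$G\cong\langle a,b,t\mid[a,t],\ b^{-1}tb=a^kt\rangle$$
for some $k\neq0$. Cubulate $\langle a,t\rangle$ with $t$ and $a^kt$ as the coordinate directions, and apply Theorem~\ref{thm:abelian}.

Let $d\geq2$. In Proposition~\ref{prop:hierarchy}.(3), some $F_v$ carries an automorphism of degree $d-1$. The degree is always less than the rank \cite[Lem.~2.16]{Mac}, so $\rk(F_v)\geq d$. Since $F_v$ is a proper free factor, $\rk(F_v)=d$. Thus this vertex group is the mapping torus of a fast automorphism. Every other $F_u$ has rank at most one, so its mapping torus is abelian. Now apply the inductive hypothesis and Theorem~\ref{thm:cyclic}.

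The last assertion follows because random automorphisms in that model are fast \cite[Prop.~7.8]{HW}.
\end{proof}

\begin{exmp}
In Gersten's group, $t$, $at$ and $a^2t$ are singular elements of a single $\Z^2$. A homomorphism that vanishes on two of them vanishes on the third, so the group is not chargeless.
\end{exmp}

\begin{exmp}
Let $\Phi$ fix $a$ and $b$ and send $c$ to $cw$, where $1\neq w\in F(a,b)$. Delage showed that $G$ is CAT(0) exactly when $w$ is not in the commutator subgroup, and asked whether his CAT(0) examples are cubulated \cite{Del}.

Put $r=cwc^{-1}$. Then $G$ is an HNN extension of $F(a,b,r)\times\langle t\rangle$, in which the stable letter conjugates $t$ to $wt$ and $r^{-1}t$ to $t$. If $w$ is not in the commutator subgroup, there is a homomorphism from the vertex group to $\Q$ that is nonzero on $t$ and vanishes on $wt$ and $r^{-1}t$. Cubulating the vertex group as in the proof of Theorem~\ref{thm:main}, we can apply Theorem~\ref{thm:abelian}. So every CAT(0) group in this family is virtually compact special.
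\end{exmp}

\begin{thebibliography}{BGGH}
\bibitem[AW]{AW} B.~Abdenbi and D.~T.~Wise, \emph{The Hrushovski property for compact special cube complexes}, J. Group Theory 27 (2024).
\bibitem[AHK]{AHK} N.~Andrew, S.~Hughes and M.~Kudlinska, \emph{Torsion homology growth of polynomially growing free-by-cyclic groups}, Rocky Mountain J. Math. 54 (2024).
\bibitem[AM]{AM} N.~Andrew and A.~Martino, \emph{Free-by-cyclic groups, automorphisms and actions on nearly canonical trees}, J. Algebra 604 (2022).
\bibitem[BFH]{BFH} M.~Bestvina, M.~Feighn and M.~Handel, \emph{The Tits alternative for $\Out(F_n)$. I}, Ann. of Math. 151 (2000).
\bibitem[BGGH]{BGGH} E.~Bongiovanni, P.~Ghosh, F.~G\"ultepe and M.~Hagen, \emph{Characterizing hierarchically hyperbolic free by cyclic groups}, arXiv:2508.15738.
\bibitem[But]{But} J.~O.~Button, \emph{Tubular free by cyclic groups act freely on CAT(0) cube complexes}, Canad. Math. Bull. 60 (2017).
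\bibitem[BK]{BK} J.~O.~Button and R.~Kropholler, \emph{Nonhyperbolic free-by-cyclic and one-relator groups}, New York J. Math. 22 (2016).
\bibitem[DKM]{DKM} F.~Dahmani, S.~Krishna M S and J.~P.~Mutanguha, \emph{Hyperbolic hyperbolic-by-cyclic groups are cubulable}, arXiv:2306.15054.
\bibitem[DL]{DL} F.~Dahmani and R.~Li, \emph{Relative hyperbolicity for automorphisms of free products and free groups}, J. Topol. Anal. 14 (2022).
\bibitem[DT]{DT} F.~Dahmani and N.~Touikan, \emph{Unipotent linear suspensions of free groups}, preprint (2023).
\bibitem[Del]{Del} L.~Delage, \emph{Which $F_3$-by-$\Z$s are CAT(0)?}, arXiv:2602.08759.
\bibitem[Ger]{Ger} S.~M.~Gersten, \emph{The automorphism group of a free group is not a CAT(0) group}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem[HP]{HP} M.~Hagen and P.~Przytycki, \emph{Cocompactly cubulated graph manifolds}, Israel J. Math. 207 (2015).
\bibitem[HW15]{HW15} M.~Hagen and D.~T.~Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the general case}, Geom. Funct. Anal. 25 (2015).
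\bibitem[HW]{HW} M.~Hagen and D.~T.~Wise, \emph{Cubulating mapping tori of some polynomial growth free group automorphisms}, arXiv:1605.07879.
\bibitem[HaW08]{HaW08} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem[HaW12]{HaW12} F.~Haglund and D.~T.~Wise, \emph{A combination theorem for special cube complexes}, Ann. of Math. 176 (2012).
\bibitem[Hru]{Hru} E.~Hrushovski, \emph{Extending partial isomorphisms of graphs}, Combinatorica 12 (1992).
\bibitem[HrW]{HrW} G.~C.~Hruska and D.~T.~Wise, \emph{Finiteness properties of cubulated groups}, Compos. Math. 150 (2014).
\bibitem[HsW10]{HsW10} T.~Hsu and D.~T.~Wise, \emph{Cubulating graphs of free groups with cyclic edge groups}, Amer. J. Math. 132 (2010).
\bibitem[HsW15]{HsW15} T.~Hsu and D.~T.~Wise, \emph{Cubulating malnormal amalgams}, Invent. Math. 199 (2015).
\bibitem[KV]{KV} M.~Kudlinska and M.~Valiunas, \emph{Free-by-cyclic groups are equationally Noetherian}, arXiv:2407.08809.
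\bibitem[Li]{Li} C.~Li, \emph{Virtual specialness of the double}, arXiv:2605.21734.
\bibitem[Mac]{Mac} N.~Macura, \emph{Detour functions and quasi-isometries}, Q. J. Math. 53 (2002).
\bibitem[MP]{MP} Z.~Munro and H.~Petyt, \emph{Coarse obstructions to cocompact cubulation}, arXiv:2407.09275.
\bibitem[Rey]{Rey} E.~Reyes, \emph{On cubulated relatively hyperbolic groups}, Geom. Topol. 27 (2023).
\bibitem[Sag]{Sag} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).
\bibitem[She]{She} S.~Shepherd, \emph{Imitator homomorphisms for special cube complexes}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem[Wis00]{Wis00} D.~T.~Wise, \emph{Subgroup separability of graphs of free groups with cyclic edge groups}, Q. J. Math. 51 (2000).
\bibitem[Wis14]{Wis14} D.~T.~Wise, \emph{Cubular tubular groups}, Trans. Amer. Math. Soc. 366 (2014).
\bibitem[Wis21]{Wis21} D.~T.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton University Press, 2021.
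\bibitem[WW]{WW} D.~T.~Wise and D.~J.~Woodhouse, \emph{A cubical flat torus theorem and the bounded packing property}, Israel J. Math. 217 (2017).
\end{thebibliography}
\end{document}
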